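\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\newtheorem*{main}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The components of the Julia set\\ of a hyperbolic H\'enon map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the connected components of the Julia set of a hyperbolic complex H\'enon map, with no restriction on the Jacobian. Finitely many of them are quasi-solenoids, and each of the others is a product of two locally connected plane continua. This removes the dissipativity hypothesis from the structure theorem of Dujardin and Lyubich, and in particular covers volume preserving maps.
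\end{abstract}

\section{Introduction}

A complex H\'enon map is a finite composition $f$ of automorphisms of $\CC^2$ of the form $(z,w)\mapsto (p(z)+aw,z)$, where $a\neq 0$ and $p$ is a polynomial of degree at least $2$. We write $d$ for the degree of $f$ and $\Jac f$ for its Jacobian determinant, which is constant. The map is hyperbolic if its Julia set $J$ is a hyperbolic set.

Call a connected set trivial if it is a point. The Julia set of a hyperbolic polynomial in one variable has finitely many non-trivial periodic components, and every non-trivial component is eventually mapped onto one of them. One would like to have a counterpart in two variables.

\begin{problem}
Describe the connected components of $J$ when $f$ is hyperbolic.
\end{problem}

Bedford and Smillie \cite{BS7} showed that if $J$ is connected, it is a finite quotient of a solenoid. For disconnected $J$ the best result is due to Dujardin and Lyubich \cite{DL}. They prove that if $|\Jac f|<1/d$, then finitely many components are quasi-solenoids, and every other non-trivial component is a compact subset of an unstable manifold which is attracted to these. The bound on the Jacobian serves to make the stable slices of $J$ totally disconnected. The remaining range, which contains all volume preserving maps, has stayed open.

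\begin{problem}
Let $f$ be hyperbolic with $1/d\le|\Jac f|\le d$. Does $J$ have only finitely many non-trivial periodic components? Are they quasi-solenoids, and do they govern the other components?
\end{problem}

In this range the slices of $J$ might contain continua in both directions. So a periodic component could a priori be two-dimensional, for instance a torus carrying an Anosov map. We show that this does not happen, and solve both problems.

For $x\in J$ let $J^u(x)$ be the component of $x$ in $J\cap W^u(x)$, for the intrinsic topology of the unstable manifold $W^u(x)\simeq\CC$. Define $J^s(x)$ in the same way. Following \cite{DL}, we call a periodic component $\Lambda$ of $J$ an \emph{unstable quasi-solenoid} if it has local product structure and, for all $x\in\Lambda$, the set $\Lambda\cap W^u(x)$ is connected, locally connected and unbounded in $W^u(x)$, while $\Lambda\cap W^s(x)$ is totally disconnected. A \emph{stable quasi-solenoid} is an unstable quasi-solenoid of $f^{-1}$.

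\begin{main}
Let $f$ be any hyperbolic complex H\'enon map.
\begin{enumerate}
\item $J$ has finitely many non-trivial periodic components. Each of them is either an unstable or a stable quasi-solenoid.
\item Every other component $C$ is homeomorphic to $J^u(x)\times J^s(x)$ for any $x\in C$. Both factors are locally connected plane continua, possibly trivial.
\item The first factor is non-trivial if and only if $f^n(C)$ is attracted to a cycle of unstable quasi-solenoids as $n\to+\infty$. The second is non-trivial if and only if $f^n(C)$ is attracted to a cycle of stable quasi-solenoids as $n\to-\infty$.
\end{enumerate}
\end{main}

\begin{corollary}
The Julia set of a hyperbolic complex H\'enon map is a Cantor set if and only if all its periodic components are points. Its topological dimension is the number of types of quasi-solenoids (stable, unstable) that occur.
\end{corollary}

We do not decide which types occur for a given Jacobian. In particular, the Corollary reduces Dujardin's question on maps without attracting cycles \cite[Question 3.3]{D} to the existence of quasi-solenoids, but does not answer it.

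Several ideas in the proof are borrowed. Deriving local connectivity and finiteness properties of the slices from an estimate on external rays is due to \cite{DL}, and Lemmas \ref{null}--\ref{X} rework their arguments. Proposition \ref{gap} adapts a technique of Forn\ae ss \cite{F}, who carried bounded pieces of stable manifolds along the local product structure until they were forced to be arbitrarily small. Lemma \ref{twig} and Proposition \ref{torus} are related to the proofs of the Franks--Newhouse theorem \cite{New,H2}; the use of transverse measures is as in \cite{H2}.

Section 2 collects the known results that we need. The proofs are in Section 3.

\section{Notation and background results}

Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit. Put
$$J^\pm=\partial K^\pm,\qquad K=K^+\cap K^-,\qquad J=J^+\cap J^-.$$
The functions $G^\pm=\lim_{n\to\infty} d^{-n}\log^+\|f^{\pm n}\|$ are continuous and plurisubharmonic, with zero sets $K^\pm$. So the compact set $K$ is polynomially convex, and by Browder's theorem \cite{Br} its \v{C}ech cohomology satisfies
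\begin{equation}\label{browder}
H^2(K;\CC)=0.
\end{equation}
From now on $f$ is hyperbolic.

\begin{proposition}[\cite{BS1}]\label{BS}
The set $J$ is infinite, of saddle type, and has local product structure, and $f|_J$ is topologically mixing. For $x\in J$ the manifolds $W^s(x)\subset J^+$ and $W^u(x)\subset J^-$ are injectively immersed copies of $\CC$.

If $|\Jac f|\le 1$, then $K^-=J^-$, and near $J$ this set is laminated by the local unstable manifolds of points of $J$. Each component of the interior of $K^+$ is then the basin of an attracting fixed point of an iterate of $f$, and is biholomorphic to $\CC^2$.
\end{proposition}

For a unit vector $v$ tangent to $W^u(x)$ at $x$, let $\psi_v:\CC\to W^u(x)$ be the parametrization with $\psi_v(0)=x$ and $\psi_v'(0)=v$. The next statement needs no assumption on the Jacobian.

\begin{proposition}[{\cite[Lemma 2.2, Proposition 3.1, Remark 3.2]{DL}}]\label{rays}
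The map $\psi_v$ depends continuously on $v$. For every $\eta>0$ there is $c>0$ such that, for all $x\in J$, each point of $W^u(x)\cap\{0<G^+<c\}$ is joined to $\{G^+=c\}$ by a path in $W^u(x)\cap\{G^+>0\}$ whose length in $\CC^2$ is less than $\eta$.
\end{proposition}

Write $U(x)=J\cap W^u(x)$ and $S(x)=J\cap W^s(x)$. We always regard these as closed subsets of $\CC$, and the words ``open'', ``connected'' and ``bounded'' refer to this topology. Their components $J^u(x)$ and $J^s(x)$ will be called unstable and stable \emph{leaves}. Thus a leaf is a subset of $J$.

Fix an adapted metric $\rho$ on $J$ and put
$$S_\eps(x)=\{y\in J:\ \rho(f^nx,f^ny)<\eps\ \text{ for all } n\ge0\}.$$
There are $\eps_0>0$ and $\lambda<1$ with $\rho(fx,fy)\le\lambda\rho(x,y)$ for $y\in S_{\eps_0}(x)$. Let $d^s(x,y)\in[0,\infty]$ be the infimum of $\sum\rho(x_i,x_{i+1})$ over all chains from $x$ to $y$ with $x_{i+1}\in S_{\eps_0}(x_i)$. This distance induces the topology of $S(x)$, its small balls are the sets $S_\eps(y)$, and
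$$d^s(fx,fy)\le\lambda\, d^s(x,y).$$
Sets of finite diameter are bounded, and bounded connected sets have finite diameter. We define $U_\eps(x)$ and $d^u$ using $f^{-1}$. Diameters within leaves are measured with $d^s$ and $d^u$.

For nearby $x,y\in J$ let $[x,y]$ be the point of $S_{\eps_0}(x)\cap U_{\eps_0}(y)$. For small $\eps$, the map $(a,b)\mapsto[a,b]$ identifies $U_\eps(x)\times S_\eps(x)$ with an open subset of $J$, which we call a \emph{small box}. A \emph{box} $U\times S$ is the image of a small box under some $f^n$, $n\in\ZZ$. Its horizontal slices $U\times\{b\}$ and vertical slices $\{a\}\times S$ are open subsets of sets $U(y)$ and $S(y)$. Every compact subset of $S(x)$ lies in a vertical slice of some box, and every compact subset of $U(x)$ lies in a horizontal slice of some box.

If $y\in U(x)$, any box with $x$ and $y$ on one horizontal slice defines a germ of homeomorphism $(S(x),x)\to(S(y),y)$, the \emph{holonomy}. It does not depend on the box, and a composition of holonomies is a holonomy. The same holds with $U$ and $S$ exchanged.

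A \emph{Smale set} is a compact set $X=f(X)\subset J$ which contains $[x,y]$ whenever $x,y\in X$ are close enough.

\begin{proposition}[{\cite[Chapter 7]{R}, \cite{RS}}]\label{smale}
Let $X$ be a non-empty Smale set.
\begin{enumerate}
\item[(a)] $f|_X$ is expansive and has the shadowing property. If the $\omega$-limit set of $y\in J$ lies in $X$, then $S(y)$ meets $X$.
\item[(b)] After passing to an iterate, $X$ contains a topologically mixing Smale set $R$ with $S(x)\cap X\subset R$ for all $x\in R$. We call $R$ a repeller of $X$.
\item[(c)] If $R$ is a topologically mixing Smale set, then $U(x)\cap R$ is dense in $R$ for every $x\in R$. The sets $S(x)\cap R$ carry Radon measures of full support which are preserved by the holonomies between points of $R$.
\end{enumerate}
\end{proposition}

In (c), invariance under all holonomies follows from invariance in small boxes, since $f$ multiplies the measures by a constant.

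We use freely the elementary theory of continua \cite{Na}. In particular, a dendrite is a locally connected continuum without Jordan curves. Two of its points are joined by a unique arc, and it has the fixed point property.

\section{Proof of the Main Theorem}

We begin with three lemmas on leaves. Statements that do not mention the Jacobian apply also to $f^{-1}$, and we use their stable versions without comment.

\begin{lemma}\label{null}
Let $x\in J$.
\begin{enumerate}
\item[(a)] Every point of $U(x)$ is a limit in $W^u(x)$ of points outside $K^+$. The set $U(x)$ contains no theta curve.
\item[(b)] If $|\Jac f|\le1$, then $S(x)$ contains no Jordan curve.
\item[(c)] If $C_1,C_2,\dots$ are pairwise disjoint continua in a compact subset of $U(x)$, then $\diam C_n\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a disc in $W^u(x)$ around a point of $J$ lay in $K^+$, the iterates of $f$ would be locally uniformly bounded on it, contrary to expansion. By the maximum principle, $G^+$ would vanish near the middle arc of a theta curve in $U(x)$. This proves (a). A Jordan curve in $S(x)$ would bound a disc in $K^-\cap J^+$. If $|\Jac f|\le1$ this set is $J$, and the stable version of (a) is violated. This proves (b).

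Suppose that (c) fails, and identify $W^u(x)$ with $\CC$. Passing to a subsequence and to subcontinua, we may assume that all $C_n$ lie in a closed round annulus $A$ and join its boundary circles. Choose $y_n\in C_n$ on the middle circle. By Proposition \ref{rays} there is $c>0$ such that each point close to the middle circle with $0<G^+<c$ is joined to $\{G^+=c\}$ within $\{G^+>0\}$, without coming near $\partial A$. There is $r>0$ such that the discs of radius $r$ around the endpoints of these paths lie in $\{G^+>0\}$ and in the interior of $A$.

Take $N$ so large that among any $N$ points of $A$ some three are at mutual distances less than $r$. For $n\le N$ choose $z_n\notin K^+$ very close to $y_n$, and in particular closer to $C_n$ than to the other $N-1$ continua. Three of the paths starting at the $z_n$, say those with $n=1,2,3$, end in one of the discs. Hence a single component of $\operatorname{int}A\setminus(C_1\cup C_2\cup C_3)$ has an accessible boundary point in $\operatorname{int}A$ on each of $C_1,C_2,C_3$. Together with the two components of $\CC\setminus A$ this gives a planar embedding of the graph $K_{3,3}$, which is impossible.
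\end{proof}

\begin{lemma}\label{lc}
\begin{enumerate}
\item[(a)] Every closed connected subset of $U(x)$ is locally connected, hence locally arcwise connected.
\item[(b)] Given $\eta,\eps>0$ there is $\delta>0$ with the following property. If $d^u(y,z)<\delta$, and $J^u(y)$ and $J^u(z)$ have diameter at least $\eta$, then $y$ and $z$ are joined by an arc in $U_\eps(y)$.
\item[(c)] Among pairwise disjoint unbounded connected open subsets of a leaf, only finitely many meet a given compact subset of the leaf.
\item[(d)] Let $\alpha$ be a Jordan curve in a leaf $\sigma$, or an arc if $\sigma$ contains no Jordan curve. Then each component of $\sigma\setminus\alpha$ has exactly one boundary point in $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $B$ be a small closed ball around a point $y$ of a non-trivial closed connected set. Every component of $B$ reaches the boundary of $B$. By Lemma \ref{null}(c), only finitely many of them meet the ball of half the radius. So the component of $y$ is a neighborhood of $y$.

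(b) Suppose that $y_n,z_n$ are counterexamples with $d^u(y_n,z_n)\to0$, and that they converge to $w\in J$. Take a small box $U\times S$ around $w$ whose horizontal slices have diameter less than $\min(\eps,\eta)$, and a compact neighborhood $B$ of $w$ in $U$. The first coordinates of $y_n$ and $z_n$ tend to $w$, and their components in $B$ reach the boundary of $B$. By Lemma \ref{null}(c) only finitely many components occur. Any which occurs infinitely often contains $w$. So for large $n$ the two coordinates lie in the same component, and by (a) they are joined by an arc in it. This is a contradiction.

(c) These sets are arcwise connected. Each one that meets the compact set contains an arc of diameter at least $1$ within distance $1$ of it. Apply Lemma \ref{null}(c).

(d) If a component had two boundary points, then by (a) some arc through it would join two distinct points of $\alpha$ and avoid $\alpha$ otherwise. This creates a theta curve in the first case and a Jordan curve in the second.
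\end{proof}

Let $X^u$ be the union of the unbounded unstable leaves, and $X^s$ the union of the unbounded stable leaves. Both are invariant.

\begin{lemma}\label{X}
\begin{enumerate}
\item[(a)] $X^u$ is a Smale set, and $U(x)\cap X^u=J^u(x)$ for $x\in X^u$.
\item[(b)] $J^u(y)$ is non-trivial if and only if $S(y)$ meets $X^u$.
\item[(c)] $X^u$ has finitely many components.
\end{enumerate}
\end{lemma}

\begin{proof}
We first note the following.
\begin{itemize}
\item[$(\dagger)$] If $x_n\to x$, and for each $k\ge 0$ we have $\diam J^u(f^{-k}x_n)>1$ for large $n$, then $x\in X^u$.
\end{itemize}
Indeed, fix a small $\eta>0$, and follow an arc in $J^u(f^{-k}x_n)$ from $f^{-k}x_n$ until it first reaches distance $\eta$. A Hausdorff limit of these arcs is a continuum in $U_{2\eta}(f^{-k}x)$, containing $f^{-k}x$, of diameter at least $\eta$. Hence $\diam J^u(x)\ge\lambda^{-k}\eta$ for all $k$.

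(a) By $(\dagger)$, $X^u$ is closed. Let $x,y\in X^u$ be close and $z=[x,y]$. The map $a\mapsto[a,y]$ sends an arc of definite size in $J^u(x)$, starting at $x$, to an arc of definite size in $J^u(z)$. By Lemma \ref{lc}(b),
\begin{equation}\label{bracket}
[x,y]\in J^u(y)\subset X^u.
\end{equation}
If $y\in U(x)\cap X^u$, apply Lemma \ref{lc}(b) to $f^{-n}x$ and $f^{-n}y$ with $n$ large to get $y\in J^u(x)$.

(b) If $J^u(y)$ is non-trivial, the $\omega$-limit set of $y$ lies in $X^u$ by $(\dagger)$, and Proposition \ref{smale}(a) applies. The converse holds because holonomy sends small arcs to arcs.

(c) Cover $X^u$ by $m$ subsets so small that (\ref{bracket}) holds within each. Suppose that $X^u$ is split into $m+1$ disjoint non-empty closed parts. For $x,y$ in one of the small sets, $f^ny$ and $f^n[x,y]$ lie in one leaf, while $\rho(f^nx,f^n[x,y])\le\lambda^n\eps_0$. So for large $n$ each of the $m$ sets is mapped by $f^n$ into a single part. This contradicts $f^n(X^u)=X^u$.
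\end{proof}

The Main Theorem will follow from Lemma \ref{X} and the next two results.

\begin{theorem}\label{one}
If one of the leaves $J^u(x)$, $J^s(x)$ is unbounded, then the other is trivial.
\end{theorem}

\begin{theorem}\label{product}
If $J^u(x)$ and $J^s(x)$ are bounded, then the component of $x$ in $J$ is homeomorphic to $J^u(x)\times J^s(x)$ and is disjoint from $X^u\cup X^s$.
\end{theorem}

Both proofs rely on moving bounded pieces of leaves.

\begin{definition}
Let $T$ be a bounded connected subset of a stable leaf, and $U\times S$ a box with $\overline T\subset\{a\}\times S$. If $a'$ is joined to $a$ by an arc in $U$, the map $(a,b)\mapsto(a',b)$ is called a \emph{slide} of $T$.
\end{definition}

A slide is locally a holonomy, and it moves each point within its unstable leaf. We also observe:
\begin{itemize}
\item[$(*)$] Let $P\subset S(x)$ be a vertical slice and $F\subset S(x)$ a closed set. A component $T$ of $P\setminus F$ with compact closure in $P$ is a component of $S(x)\setminus F$.
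\end{itemize}
Indeed, the components of $S(x)\setminus F$ are arcwise connected. An arc which starts in $T$ and avoids $F$ stays in $T$ as long as it stays in $P$, so it cannot leave $P$.

\begin{definition}
Let $\Omega\subset J$ be a compact invariant union of unstable leaves, possibly empty. A \emph{gap} of $\Omega$ is a non-trivial component of some $S(x)\setminus\Omega$.
\end{definition}

\begin{proposition}\label{gap}
A bounded gap does not meet $X^u$.
\end{proposition}

\begin{proof}
Slides preserve $\Omega$, so by $(*)$ they send bounded gaps to bounded gaps. Call two bounded gaps equivalent if they are related by finitely many slides. The map $f$ permutes the equivalence classes.

\emph{Step 1. No class is periodic.} Suppose that a composition of slides gives a homeomorphism $h:\overline\Gamma\to f^{-k}(\overline\Gamma)$, where $\Gamma$ is a bounded gap and $k\ge1$. By compactness there is $D$ with $d^u(y,h(y))\le D$ on $\overline\Gamma$. Let $\phi=f^k\circ h$, a homeomorphism of $\overline\Gamma$, and let $h_j=f^{-kj}\circ\phi^j$. Since $h_{j+1}=f^{-kj}\circ h\circ\phi^j$, we have $d^u(h_jy,h_{j+1}y)\le\lambda^{kj}D$. Therefore
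$$d^u(y,h_jy)\le D/(1-\lambda)\qquad (y\in\overline\Gamma,\ j\ge0).$$
Choose $\eps>0$ such that every subset of $J$ of $\rho$-diameter at most $3\eps$ lies in a small box whose slices have diameter at most $1$. Choose $N$ with $\lambda^ND/(1-\lambda)<\eps$. By Lemma \ref{lc}(a), $\overline\Gamma$ is a union of connected sets $C_1,\dots,C_m$ with $\diam f^{-N}(C_i)<\eps$.

The set $f^{-N}h_j(C_i)$ has $\rho$-diameter at most $3\eps$, so it lies in such a box. It is a connected subset of a stable leaf, so it lies in one vertical slice. Applying $f^{N+kj}$ gives $\diam\phi^j(C_i)\le\lambda^{N+kj}$. Thus $\overline\Gamma$ is covered by $m$ sets of arbitrarily small diameter. This is absurd, since $\overline\Gamma$ is infinite.

\emph{Step 2.} Suppose that a bounded gap $\Gamma$ contains a point $x\in X^u$, and let $\mathcal O$ be the union of the gaps equivalent to $\Gamma$. By Step 1 the sets $f^n(\mathcal O)$, $n\in\ZZ$, are pairwise disjoint.

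Every $y\in J^u(x)$ is outside $\Omega$ and, by holonomy, has a non-trivial stable leaf. So it lies in a gap $\Gamma(y)$. By sliding, the set $E$ of those $y$ for which $\Gamma(y)$ is bounded is open in $J^u(x)$, and the class of $\Gamma(y)$ is locally constant on $E$. Let $O$ be the component of $x$ in $E$. Then $\Gamma(y)\subset\mathcal O$ for all $y\in O$.

If $O=J^u(x)$, put $e=x$ and let $n\to-\infty$. Otherwise let $e$ be a boundary point of $O$ in $J^u(x)$, so that $\Gamma(e)$ is unbounded, and let $n\to+\infty$. In both cases one of the sets $f^n(O)$, $f^n(\Gamma(e))$ is unbounded, and the diameter of the other tends to infinity or is infinite.

Pass to a subsequence along which $f^ne$ converges, and write $f^ne=(a_n,b_n)$ in a small box $U\times S$ around the limit. There are arcs $A_n\subset U$ and $B_n\subset S$, in fixed compact sets and with diameters bounded below, such that
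$$b_n\in B_n,\qquad \{a_n\}\times B_n\subset f^n(\Gamma(e)),\qquad A_n\times\{b_n\}\subset f^n(O).$$
Since $e\in\overline O$, we may start $A_n$ so close to $a_n$ that it is joined to $a_n$ by an arc in $U$. Then for each $a\in A_n$ the arc $\{a\}\times B_n$ avoids $\Omega$, and it contains the point $(a,b_n)\in f^n(O)$. Hence $A_n\times B_n\subset f^n(\mathcal O)$.

These products are therefore pairwise disjoint. By Ramsey's theorem there is a subsequence along which the $A_n$ are pairwise disjoint or the $B_n$ are pairwise disjoint. This contradicts Lemma \ref{null}(c).
\end{proof}

Put $W=X^u\cap X^s$. It is a Smale set, and the main task is to show that it is empty.

\begin{lemma}\label{sat}
If one of the leaves through $x$ is unbounded and the other is non-trivial, then $x\in W$. For $x\in W$ we have $S(x)\cap W=J^s(x)$ and $U(x)\cap W=J^u(x)$.
\end{lemma}

\begin{proof}
The first assertion is Proposition \ref{gap} with $\Omega=\emptyset$, applied to $f$ and to $f^{-1}$. Let $x\in W$ and $y\in J^s(x)$. Then $J^s(y)$ is unbounded, and $J^u(y)$ is non-trivial by Lemma \ref{X}(b). So $y\in W$. The reverse inclusion is in Lemma \ref{X}(a), and the unstable case is symmetric.
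\end{proof}

If $R$ is a repeller of $W$, let
$$V=W\cap\bigcup_{x\in R}U(x)$$
be its basin. It is an invariant union of unstable leaves. If $y\in W$ is close to $x\in R$, then $[x,y]\in R$ and so $y\in V$. By invariance $V$ is open in $W$. We write $\partial V$ for its boundary in $W$.

\begin{lemma}\label{twig}
Suppose that $\partial V$ contains no arc of a stable leaf. Then every $y\in V$ has a neighborhood in $J^s(y)$ which is homeomorphic to an open interval.
\end{lemma}

\begin{proof}
Transport the measures of Proposition \ref{smale}(c) by holonomy. We obtain Radon measures $m$ of full support on the sets $J^s(y)\cap V$, preserved by the holonomies between points of $V$. By a \emph{twig} at $c$ we mean a bounded component $T$ of $J^s(c)\setminus\{c\}$ whose closure $T\cup\{c\}$ lies in $V$. Then $0<m(T)<\infty$. By $(*)$, a slide sends a twig to a twig of the same measure.

\emph{Step 1. Twigs of bounded measure have bounded diameter.} Fix a small $\eps>0$. There is a compact set $V_0\subset V$ which meets every stable arc of diameter at least $\eps$ contained in $V$. Otherwise a Hausdorff limit of arcs of diameter $\eps$ would give a non-trivial stable continuum, hence an arc, in $\partial V$. Let $\delta\le\eps$ be given by Lemma \ref{lc}(b) with $\eta=1$. By compactness and holonomy invariance there is $m_0>0$ with $m(S_\delta(y)\cap V)\ge m_0$ for all $y\in V_0$.

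Suppose that a twig $T$ at $c$ has a point at distance more than $(4k+1)\eps$ from $c$. An arc joining them in $\overline T$ contains points $y_1,\dots,y_k\in V_0$ with $4j\eps\le d^s(c,y_j)\le(4j+1)\eps$. The sets $S_\delta(y_j)\cap V$ are disjoint, and they lie in $T$ by Lemma \ref{lc}(b). So $km_0\le m(T)$.

\emph{Step 2. There is no twig at a point $c\in R$.} Suppose that $T$ is one. Let $E$ be the set of points of $J^u(c)$ at which there is a twig of measure $m(T)$. By sliding, $E$ is open in $J^u(c)$. Suppose that $y_n\in E$ converge to $e$ in $J^u(c)$. By Step 1 there is $N$ such that $f^N$ makes all the corresponding twigs very small. So for large $n$ their closures lie in vertical slices of one box around $e$, and they can be slid to $e$. Thus $E$ is also closed, and $E=J^u(c)$.

We have $T\subset R$, and $U(c)\cap R$ is dense in $R$. Taking the bracket of a point of $T$ with a nearby point of $U(c)\cap R$, we find $y\in T\cap J^u(c)$. Let $T'$ be a twig at $y$ with $m(T')=m(T)$. The set $J^s(c)\setminus T$ is connected and unbounded, so it lies in a component $Y\ne T'$ of $J^s(c)\setminus\{y\}$. Hence $T'\subset T\setminus Y$. But $Y$ is open and contains $c\in\overline T$, so $m(T\cap Y)>0$. This is a contradiction.

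\emph{Step 3.} Take a stable leaf $\sigma\subset R$ and $\alpha\subset\sigma$ as in Lemma \ref{lc}(d). Each component of $\sigma\setminus\alpha$ has a single boundary point $c$. It is therefore a component of $\sigma\setminus\{c\}$, and it is unbounded by Step 2. By Lemma \ref{lc}(c) there are finitely many such components. So some open subarc of $\alpha$ is open in $\sigma$. As in Step 2, $U(y)$ meets this subarc for every $y\in V$. The lemma follows by holonomy.
\end{proof}

\begin{proposition}\label{torus}
Suppose that $|\Jac f|\le1$ and $W\neq\emptyset$. Then, after passing to an iterate, $W$ contains an invariant $2$-torus $R$ on which $f$ is topologically conjugate to a hyperbolic linear automorphism. The stable and unstable lines of $R$ are leaves.
\end{proposition}

\begin{proof}
Let $R$ be a repeller of $W$, with basin $V$. If $x\in\partial V$ and $y\in V$ is close to $x$, then $[x,y]\in V$. So $x$ is a limit in $J^s(x)$ of points of $V$, and by holonomy every point of $J^u(x)$ belongs to $\partial V$. Hence Proposition \ref{gap} applies to $\Omega=\partial V$.

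Let $\sigma$ be a stable leaf in $W$. The components of $\sigma\cap V$ are gaps of $\partial V$ and lie in $X^u$. So they are unbounded, and by Lemma \ref{lc}(c) they form a locally finite family. Their closures cover $\sigma\cap\partial V$. If $\alpha\subset\sigma\cap\partial V$ were an arc, each of these closures would meet $\alpha$ in at most one point, by Lemmas \ref{null}(b) and \ref{lc}(d). This is impossible. Hence Lemma \ref{twig} applies, and the components of $\sigma\cap V$ are open arcs. Each has at most two boundary points, because accessible points are dense in its boundary. So $\sigma\cap\partial V$ is discrete.

Let $x\in\partial V$. If $y\in\partial V$ is close enough to $x$, then $[x,y]\in J^s(x)\cap\partial V$ must equal $x$, so that $y\in U_{\eps_0}(x)$. Thus finitely many sets $U_{\eps_0}(x)$ cover $\partial V$. Applying $f^{-n}$, we see that $\partial V$ is finite. Being a union of unbounded leaves, it is empty.

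So $V$ is compact. For each $\eps>0$ the set $N_\eps=W\cap\bigcup_{x\in R}U_\eps(x)$ is a neighborhood of $R$ in $W$, and its forward images increase to $V$. By compactness and invariance $V\subset N_\eps$. Hence $V=R$, and $R$ is open and closed in $W$.

It follows that $R$ is also a repeller of $W$ for $f^{-1}$, equal to its own basin. By Lemma \ref{twig} for $f^{-1}$, its unstable leaves are one-dimensional manifolds as well. By the local product structure $R$ is a closed surface, and it is connected since it has a dense leaf. Hiraide \cite{H1} proved that an expansive homeomorphism of a closed connected surface with the shadowing property is conjugate to a hyperbolic automorphism of the torus; see also \cite[Theorem 9.1]{Nek}. The last assertion follows from Lemma \ref{sat}.
\end{proof}

\begin{proposition}\label{notorus}
If $|\Jac f|\le 1$, there is no torus $R$ as in Proposition \ref{torus}.
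\end{proposition}

\begin{proof}
Suppose that there is one. Passing to an iterate, we may assume that the linear model has positive eigenvalues. Let $p\in R$ be a fixed point. Each leaf in $R$ is a properly embedded line in a copy of $\CC$, and so has two sides. The sides of $J^u(p)$ and $J^s(p)$ are invariant under $f$.

Both sides of $J^s(p)$ contain points outside $K^-$, since otherwise $S(p)$ would have interior, contrary to Lemma \ref{null}(b). By invariance there are such points arbitrarily close to $p$. We distinguish two cases for the unstable leaf.

\medskip
\emph{Case 1. Both sides of $J^u(p)$ contain points outside $K^+$.} By Proposition \ref{BS}, an open neighborhood of $p$ in $K^-$ is homeomorphic to $\Delta^u\times(\Delta^s\cap J)$. Here $\Delta^u\subset W^u(p)$ and $\Delta^s\subset W^s(p)$ are small discs around $p$, and $\Delta^u\times\{t\}$ is a local unstable manifold through $t$.

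Choose $e_+,e_-\in\Delta^u\setminus K^+$ on opposite sides of $J^u(p)$. Choose a continuous map $\chi^u:W^u(p)\setminus\{e_\pm\}\to\RR/\ZZ$ which vanishes outside a compact subset of $\Delta^u$ and has degree $\pm1$ around $e_\pm$. The Jordan curve $J^u(p)\cup\{\infty\}$ separates $e_+$ from $e_-$, so $\chi^u$ has degree $\pm1$ along it. Shrink $\Delta^s$ so that $(e_\pm,t)\notin K^+$ for all $t\in\Delta^s\cap J$. Then define $\chi^s$ on $W^s(p)$ in the same way, using two points of $\Delta^s\setminus K^-$ on opposite sides of $J^s(p)$.

Let $\wedge:(\RR/\ZZ)^2\to S^2$ be the map which collapses the two coordinate circles to a base point. Put
$$\Xi(\zeta,t)=\chi^u(\zeta)\wedge\chi^s(t)$$
on the part of $K$ lying in the chart, and send the rest of $K$ to the base point. The singularities of $\chi^u$ and $\chi^s$ lie off $K$, so $\Xi:K\to S^2$ is continuous.

Near $p$, the torus $R$ has coordinates $(s,t)\in J^u(p)\times J^s(p)$, where $t$ is the same coordinate as above. If $\Delta^s$ was taken small enough, the loops $s\mapsto\chi^u(\zeta(s,t))$ with $t\in\Delta^s$ are uniformly close to the one with $t=p$. So $\Xi|_R$ is homotopic to the map given by $(s,t)\mapsto\chi^u(s)\wedge\chi^s(t)$, which has degree $\pm1$. The pullback by $\Xi$ of the generator of $H^2(S^2;\CC)$ is therefore non-zero. This contradicts (\ref{browder}).

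\medskip
\emph{Case 2. One side of $J^u(p)$ lies in $K^+$.} Let $\tau^t$ be a linear flow on $R$ along the unstable lines, so that $f\circ\tau^t=\tau^{\beta t}\circ f$ with $\beta>1$. Let $H_x\subset W^u(x)$ be the side to the left of the oriented line $J^u(x)$. We choose the direction of the flow so that $H_p\subset K^+$. Let $\Phi_x$ be the conformal map of the upper half-plane onto $H_x$ which sends $0,1,\infty$ to $x,\tau^1x,\infty$.

We claim that $\Phi_x$ depends continuously on $x\in R$. For a unit unstable vector $v$ at $x$, put $\gamma_v(t)=\psi_v^{-1}(\tau^tx)$. For small $|t|$ this is continuous in $(v,t)$. In the coordinate $t$ the map $f$ is multiplication by $\beta$, and in the coordinates $\psi_v$ it is linear and uniformly expanding. Hence $\gamma_v(t)$ is continuous for all $t$, and it tends to $\infty$ with $|t|$ uniformly in $v$. So the parametrized Jordan curves $\gamma_v$ in the sphere vary continuously in the uniform topology. By Rad\'o's theorem \cite[Theorem 2.11]{P} the same is true of the conformal maps of the closed half-plane onto their left sides. This proves the claim.

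The set of $x$ with $H_x\subset K^+$ is thus closed. It contains the dense line $J^u(p)$, so it is all of $R$. By Lemma \ref{null}(a), $H_x$ misses $J$, so it lies in the interior of $K^+$. The set $M=\bigcup_{x\in R}H_x$ is connected and invariant. Hence it lies in the basin $\mathcal B\simeq\CC^2$ of an attracting fixed point $o$. Backward orbits in $M$ approach $R$, so $M$ lies in $\mathcal B^*=\mathcal B\setminus\{o\}\cong S^3\times\RR$.

Define $\Theta:R\times(0,\infty)\to M$ by $\Theta(x,t)=\Phi_x(it)$. For points on the same unstable line, the maps $\Phi_x$ differ by real affine changes of variable. So $\Theta$ is a continuous bijection. It satisfies $f(\Theta(x,t))=\Theta(fx,c(x)t)$, where $c$ is continuous and $c>1$ because $\beta>1$. Thus the iterates of the compact set $\Theta(R\times[1,\max c])$ cover $M$. Only finitely many of them meet a given compact subset of $\mathcal B^*$, so $\Theta$ is proper. Therefore $M$ is a closed subset of $\mathcal B^*$ homeomorphic to $R\times\RR$, and $f$ acts on $H^1(M;\QQ)=\QQ^2$ by a hyperbolic integer matrix. In particular $f^2$ leaves no line in $\QQ^2$ invariant.

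We now use rational coefficients. By Alexander duality $H_1(\mathcal B^*,\mathcal B^*\setminus M)\cong H^3_c(M)=\QQ$. Since $H_1(\mathcal B^*)=0$, the set $\mathcal B^*\setminus M$ has two components $O_1,O_2$, and both are invariant under $f^2$. The Mayer--Vietoris sequence in \v{C}ech cohomology for the closed sets $E_i=O_i\cup M$ gives $H^1(E_1)\oplus H^1(E_2)\cong H^1(M)$. The summands are invariant under $f^2$, so one of them, say the first, maps onto $H^1(M)$. Taking cup products, we see that $H^2(E_1)\to H^2(M)$ is onto. By exactness
$$H^3(\mathcal B^*)\to H^3(E_1)\oplus H^3(E_2)$$
is injective.

On the other hand, join a point of $O_i$ to its image under $f^2$ by a path in $O_i$, and concatenate all forward and backward images of this path under $f^2$. This gives a proper path in $O_i$ from one end of $\mathcal B^*$ to the other. It is Poincar\'e dual to a generator of $H^3(\mathcal B^*)$, which therefore vanishes on the complement of the path, and in particular on $E_{3-i}$. This holds for $i=1,2$, contradicting injectivity.
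\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Replacing $f$ by $f^{-1}$ if necessary, we may assume that $|\Jac f|\le1$. Propositions \ref{torus} and \ref{notorus} give $W=\emptyset$. Now apply Lemma \ref{sat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Again assume that $|\Jac f|\le1$. Put $A=J^u(x)$ and $B=J^s(x)$. Then $B$ is a dendrite or a point. By Theorem \ref{one}, $J^u(b)$ is bounded for all $b\in B$, and $J^s(a)$ is bounded for all $a\in A$.

Let $\mathcal Z$ be the set of triples $(a,b,z)$ with $a\in U(x)$, $b\in S(x)$ and $z\in S(a)\cap U(b)$. Near such a triple we use the chart
$$(a',b')\mapsto\big(a',b',[h(a'),h'(b')]\big),$$
where $h$ and $h'$ are the holonomies from $a$ to $z$ and from $b$ to $z$. These charts are compatible. They make $\mathcal Z$ a Hausdorff space for which the projections to $U(x)\times S(x)$ and to $J$ are local homeomorphisms.

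For $b\in B$, the compact leaf $J^u(b)$ lies in a horizontal slice of a box. By the unstable version of $(*)$, it slides in this box onto $J^u(b')$ for all $b'$ in a connected neighborhood of $b$ in $B$. Composing finitely many such slides along the unique arc from $x$ to $b$, we get a homeomorphism
$$\Phi(\cdot,b):A\to J^u(b),\qquad\text{with }\ \Phi(a,b)\in J^s(a)\ \text{ and }\ \Phi(x,b)=b.$$
It is independent of choices, by uniqueness of path lifting in $\mathcal Z$. For $b'$ near $b$, the arcs from $x$ to $b$ and to $b'$ differ only near $b$. So $\Phi(\cdot,b')$ is $\Phi(\cdot,b)$ followed by a slide in a single box. Hence $(a,b)\mapsto(a,b,\Phi(a,b))$ is a continuous section of $\mathcal Z$ over $A\times B$.

We show that $\Phi$ is injective. If $\Phi(a,b)=\Phi(a',b')$, then $b'\in J^u(b)$, so $b'=\Phi(a'',b)$ for some $a''\in A$. The map $\Phi(a'',\cdot)$ sends $B$ continuously into $J^s(b')=B$, and so has a fixed point $b_0$. From $\Phi(a'',b_0)=b_0=\Phi(x,b_0)$ we get $a''=x$. Hence $b'=b$, and then $a'=a$.

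A section of a local homeomorphism over a compact subset of a metrizable space extends to a neighborhood \cite[Th\'eor\`eme II.3.3.1]{G}. So $\Phi$ extends to a local homeomorphism from a neighborhood of $A\times B$ in $U(x)\times S(x)$ into $J$. As $A$ and $B$ are compact components of locally compact spaces, they have bases of compact open neighborhoods $A'$ and $B'$. The sets $\Phi(A'\times B')$ are open and closed in $J$, and their intersection is the connected set $\Phi(A\times B)$. This set is therefore the component of $x$. The leaves through $\Phi(a,b)$ are $J^u(b)$ and $J^s(a)$, which are bounded.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem \ref{product}, a component of $J$ which meets $X^u\cup X^s$ is contained in this union. By Theorem \ref{one}, the closed sets $X^u$ and $X^s$ are disjoint. So their components are components of $J$. By Lemma \ref{X} they are finite in number, hence periodic, and they have local product structure. If $\Lambda$ is a component of $X^u$ and $x\in\Lambda$, then $\Lambda\cap W^u(x)=J^u(x)$ is connected, locally connected and unbounded, and $\Lambda\cap W^s(x)$ is totally disconnected by Theorem \ref{one}. Thus $\Lambda$ is an unstable quasi-solenoid. In the same way the components of $X^s$ are stable quasi-solenoids.

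Any other component is of the form $C=\Phi(A\times B)$ as in Theorem \ref{product}, and $A$, $B$ are locally connected by Lemma \ref{lc}(a). Suppose that $A$ is non-trivial. The unstable leaves $\Phi(A\times\{b\})$ then have diameters bounded below, so by $(\dagger)$ all limit points of the sets $f^n(C)$, $n\to+\infty$, lie in $X^u$. As $C$ is connected, it is attracted to a single cycle of components of $X^u$. Conversely, if $C$ is attracted to $X^u$, then $A$ is non-trivial by Proposition \ref{smale}(a) and Lemma \ref{X}(b). The same holds for $B$ and $f^{-1}$. In particular, since $C$ is disjoint from $X^u\cup X^s$, it can be periodic only if it is a point. This proves all three assertions.
\end{proof}

\begin{proof}[Proof of the Corollary]
By Lemma \ref{X}(b), the sets $U(x)$ are totally disconnected if $X^u=\emptyset$. In any case they have dimension at most $1$, being closed and nowhere dense in $\CC$. The same holds for the sets $S(x)$. By the local product structure, $\dim J$ is at most the number of non-empty sets among $X^u$ and $X^s$. If one of them is non-empty, $J$ contains an arc. If $x\in X^u$ and $y\in X^s$, then $S(x)$ meets $U(y)$ because $f|_J$ is mixing. Both leaves through an intersection point are non-trivial, so $J$ contains a product of two arcs. Finally, $J$ has no isolated points, so it is a Cantor set exactly when $X^u=X^s=\emptyset$.
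\end{proof}

\begin{thebibliography}{New}

\bibitem[BS1]{BS1} E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\CC^2$: currents, equilibrium measure and hyperbolicity, \emph{Invent. Math.} 103 (1991), 69--99.

\bibitem[BS7]{BS7} E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\CC^2$. VII. Hyperbolicity and external rays, \emph{Ann. Sci. \'Ecole Norm. Sup.} 32 (1999), 455--497.

\bibitem[Br]{Br} A. Browder, Cohomology of maximal ideal spaces, \emph{Bull. Amer. Math. Soc.} 67 (1961), 515--516.

\bibitem[D]{D} R. Dujardin, Some remarks on the connectivity of Julia sets for 2-dimensional diffeomorphisms, in \emph{Complex Dynamics}, Contemp. Math. 396, 2006; arXiv:math/0412162.

\bibitem[DL]{DL} R. Dujardin and M. Lyubich, Structure of hyperbolic polynomial automorphisms of $\CC^2$ with disconnected Julia sets, arXiv:2309.14135.

\bibitem[F]{F} J. E. Forn\ae ss, The Julia set of H\'enon maps, \emph{Math. Ann.} 334 (2006), 457--464.

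\bibitem[G]{G} R. Godement, \emph{Topologie alg\'ebrique et th\'eorie des faisceaux}, Hermann, 1958.

\bibitem[H1]{H1} K. Hiraide, Expansive homeomorphisms with the pseudo-orbit tracing property on compact surfaces, \emph{J. Math. Soc. Japan} 40 (1988), 123--137.

\bibitem[H2]{H2} K. Hiraide, A simple proof of the Franks--Newhouse theorem on codimension-one Anosov diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 21 (2001), 801--806.

\bibitem[Na]{Na} S. B. Nadler, \emph{Continuum Theory: An Introduction}, Marcel Dekker, 1992.

\bibitem[Nek]{Nek} V. Nekrashevych, Locally connected Smale spaces, pinched spectrum, and infra-nilmanifolds, arXiv:1210.7383.

\bibitem[New]{New} S. Newhouse, On codimension one Anosov diffeomorphisms, \emph{Amer. J. Math.} 92 (1970), 761--770.

\bibitem[P]{P} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem[R]{R} D. Ruelle, \emph{Thermodynamic Formalism}, Addison-Wesley, 1978.

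\bibitem[RS]{RS} D. Ruelle and D. Sullivan, Currents, flows and diffeomorphisms, \emph{Topology} 14 (1975), 319--327.

\end{thebibliography}

\end{document}
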